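\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hcat}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\fpqc}{\mathrm{fpqc}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Spec}{Spec}
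\DeclareMathOperator{\Desc}{Desc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\suc}{suc}
\DeclareMathOperator{\cl}{cl}

\title{Absolute descent and the failure of fpqc descent\\
for algebraic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that fpqc descent is not effective for algebraic spaces, and
that an algebraic stack need not be a stack for the fpqc topology.
Spaces and stacks are understood as in the Stacks project, without
separation hypotheses, and the examples exist in every characteristic.
The covers are obtained from Zariski covers by collapsing a closed
subscheme to a point. They acquire sections
over a finite family of monomorphisms, and descent along split
covers then identifies descent data with clutching data.

The same covers show that Grothendieck's comparison of \'etale and flat
cohomology does not extend to the fpqc topology. For a smooth
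commutative algebraic group over an algebraically closed field, it
extends if and only if the identity component is unipotent. We also
obtain a non-effective fpqc descent datum on a smooth and proper
algebraic stack.

For the multiplicative group we determine the exact range of the
comparison. \'Etale and fpqc cohomology agree on all schemes in degrees
at most two, and in no higher degree.
\end{abstract}

\section{Introduction}

A class of geometric objects is local for a topology when its members
can be constructed on a cover and then glued. Schemes are local for the
Zariski topology but not for the \'etale topology, and algebraic spaces
repair this defect. By a theorem of Artin, they are then local for the
fppf topology as well \cite{Artin1974}, \cite[Tag~0ADV]{Stacks}. The
same holds for algebraic stacks and for higher Artin stacks
\cite{Toen2011,deGaayFortman2026}. The parallel statement in cohomology
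is Grothendieck's theorem that \'etale and fppf cohomology agree for
smooth commutative coefficients \cite[Th\'eor\`eme~11.7]{BrauerIII}.

Faithfully flat descent of modules needs no finite presentation
hypothesis on the cover. This raises three questions which, to our
knowledge, have remained open.
\begin{enumerate}[label=(Q\arabic*),leftmargin=3.2em]
\item Is every fpqc descent datum of algebraic spaces effective?
\item Is every algebraic stack a stack for the fpqc topology?
\item Do \'etale and fpqc cohomology agree for smooth commutative
coefficients?
\end{enumerate}

The partial answers in the literature are positive. Fpqc descent is
effective for quasi-affine morphisms \cite[Expos\'e~VIII]{SGA1}, for
ind-quasi-affine morphisms by a theorem of Gabber
\cite[Tag~0APK]{Stacks}, and for finitely presented \'etale morphisms
\cite{Rydh2010}. Algebraic spaces are fpqc sheaves, and algebraic
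stacks with ind-quasi-affine diagonal are fpqc stacks
\cite[Tags~0APL and~0GRH]{Stacks}. Cohomology satisfies fpqc descent
for quasi-coherent coefficients, for torsion \'etale coefficients
\cite{BhattMathew2021}, and for finite locally free coefficients
\cite{CesnaviciusScholze2024}. It is also known that a sheaf with a
representable fpqc atlas need not be algebraic; see the example of
de~Jong referred to in \cite{Landi2026}. Question (Q1) concerns the
more special situation in which the cover comes from the base.

We answer all three questions in the negative. We organize the argument
around two principles:
\begin{enumerate}
\item \emph{Absolute viewpoint.} Wherever a cover acquires a section,
its descent object is known for every functor at once.
\item \emph{Collapsing viewpoint.} Collapsing a sufficiently ramified
divisor to a point preserves faithfully flat morphisms and fibre
products.
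\end{enumerate}

\paragraph{Absolute viewpoint.}
Let $p\colon Y\to S$ be a morphism, and let $Y^{[q]}$ be its $q$-fold
fibre power. A contravariant functor $F$ has a descent object
\[
  \Desc_F(p)=\lim_{\Delta}F(Y^{[\bullet]}).
\]
Lucatelli Nunes \cite{Nunes2026} shows that a retraction of the map
from an augmented pseudocosimplicial object to its d\'ecalage makes
descent effective, and that this property survives every
pseudofunctor. A section of $p$ provides such a retraction. This
recovers the theorem of Janelidze and Tholen on split epimorphisms
\cite{JanelidzeTholen1997}.

We apply this classical split case after base change along morphisms $P\to S$
that factor through $Y$. Nothing is assumed about $F$, and $P\to S$
need not be flat. A descent datum along $p$ therefore always determines
objects over such schemes $P$. We shall find covers for which finitely
many of these objects determine the descent datum and can be prescribed
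freely.

\paragraph{Collapsing viewpoint.}
Let $k$ be an algebraically closed field and let $Q=\Spec R$ be an
affine $k$-scheme. We call a proper ideal $J\subset R$ \emph{deep} if
it is generated by nonzerodivisors $f_0,f_1,\ldots$ with
$f_m\in f_{m+1}^2R$. Put $D=V(J)$. For $U=\Spec R'$ flat over $Q$, the
scheme
\[
  U/D=\Spec(k\oplus JR')
\]
is obtained by collapsing the preimage of $D$ to a base point. This is
a pinching in the sense of Ferrand \cite{Ferrand2003}. If $U\to Q$ is
faithfully flat, then so is $U/D\to Q/D$. This fact is a form of the
behaviour of the functor $B\mapsto B_{!!}$ of Gabber and Ramero
\cite{GabberRamero2003}, and we include a direct proof.

Disjoint unions collapse to wedges. A Zariski cover of $Q$ thus becomes
a faithfully flat cover of $Q/D$ by a wedge.

\subsection*{Clutching}

The two principles together compute the descent objects of this cover.

\medskip
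\noindent\textbf{Theorem A (Clutching).}
\emph{Let $U_1,\ldots,U_r$ be an affine open cover of $Q$, and put
$U_I=\bigcap_{i\in I}U_i$. The morphism
$p\colon\bigvee_i U_i/D\to Q/D$ is faithfully flat. For every functor
$F$ that carries wedges to fibre products,
\[
  \Desc_F(p)\simeq\lim_{I\neq\emptyset}F(U_I/D).
\]}

Thus fpqc descent forces an excision property for pinchings. This may
be compared with the relation between excision and arc-descent found by
Bhatt and Mathew \cite{BhattMathew2021}. Here the covers are flat.

\subsection*{Algebraic spaces and algebraic stacks}

Take for $Q$ an infinitely ramified cover of the plane, and for $D$ the
boundary of a square. Then $Q/D$ behaves like a $2$-sphere. Theorem~A
allows us to glue two trivial torsors on its hemispheres by a function
with nonzero winding number on the equator. The resulting object has no
section on any \'etale neighbourhood of the base point.

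\medskip
\noindent\textbf{Theorem B (Non-effective descent).}
\emph{Let $G$ be the smooth group algebraic space $\Ga/\Z$, where $k$
has characteristic zero, or $\Gm/u^{\Z}$, where $u\in k^\times$ has
infinite order. There are a faithfully flat morphism $Y\to S$ of affine
$k$-schemes and a descent datum on the trivial torsor $G\times Y$ that
is not effective in algebraic spaces. In particular, the algebraic
stack $BG$ is not a stack for the fpqc topology.}
\medskip

Every nonempty scheme receives a morphism from the spectrum of such a
field. Hence (Q1) and (Q2) have negative answers over every nonempty
base.

\subsection*{The comparison of \'etale and fpqc cohomology}

The same construction gives spheres of every dimension. Each has a
fundamental class in fpqc cohomology, and a weight argument shows that
this class survives strict henselization in dimensions at least two.

\medskip
\noindent\textbf{Theorem C (Comparison).}
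\emph{Let $G$ be a smooth commutative algebraic group over $k$. The
maps $H^n_{\et}(X,G)\to H^n_{\fpqc}(X,G)$ are bijective for all $n$ and
all $k$-schemes $X$ if and only if $G^0$ is unipotent. Otherwise,
surjectivity fails in every degree $n\geq3$. If $G$ is not affine, it
also fails in degree $2$.}
\medskip

In degree two, this yields a non-effective fpqc descent datum on the
classifying stack of an elliptic curve, which is smooth and proper.
For the multiplicative group, the bound in Theorem~C is exact.

\medskip
\noindent\textbf{Theorem D (The fpqc Brauer group).}
\emph{For every scheme $X$ and every $n\leq2$, the map
$H^n_{\et}(X,\Gm)\to H^n_{\fpqc}(X,\Gm)$ is bijective.}
\medskip

The cases $n\leq1$ are classical. The closest result we know in degree
two is Stefanich's classification of invertible linear categories over
G-rings \cite{Stefanich2023}.

The scope of the counterexamples is as follows. The space in Theorem~B
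is not quasi-separated, and we make no assertion about quasi-separated
spaces. The groups in Theorem~C are separated and of finite type. All
our counterexamples have a non-noetherian base, and we do not address
noetherian bases.

\subsection*{Organization}

Section~\ref{sec:absolute} recalls absolute descent in the form needed
here. Section~\ref{sec:collapse} studies collapses and proves
Theorem~A. Section~\ref{sec:spaces} constructs the spheres and proves
Theorem~B. Section~\ref{sec:cohomology} proves Theorem~C and applies it
to gerbes. Section~\ref{sec:brauer} proves Theorem~D.

\section{Descent objects and absolute descent}
\label{sec:absolute}

We shall apply descent along split covers both to groupoids and to
complexes. We therefore
state the absolute descent theorem in an $\infty$-category.

\subsection{Conventions}

Schemes belong to a fixed universe, and sheaves and their cohomology
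are formed in a larger one. Algebraic spaces and algebraic stacks are
those of \cite{Stacks}. Algebraic groups are of finite type. Until
Section~\ref{sec:brauer}, we work over an algebraically closed field
$k$.

The symbol $\Hcat$ denotes an $\infty$-category with small limits.
Complexes of abelian groups are regarded as objects of the derived
$\infty$-category. A complex is \emph{coconnective} if its cohomology
vanishes in negative degrees. Limits of cosimplicial coconnective
complexes commute with filtered colimits, since each cohomology group
depends on finitely many cosimplicial degrees.

\subsection{Successor contractions}

Let $\dot\Delta$ be the category of finite ordinals, including the
empty one. Let $\suc$ be the endofunctor that adjoins a least element,
and let $\delta\colon\mathrm{id}\to\suc$ be the natural inclusion.

\begin{definition}[Successor contraction \cite{Nunes2026}]
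A \emph{successor contraction} on $K\colon\dot\Delta\to\Hcat$ is a
retraction of the natural transformation
$K\delta\colon K\to K\circ\suc$.
\end{definition}

The following is the $\infty$-categorical form of
\cite[Theorem~A]{Nunes2026}.

\begin{proposition}[Absolute descent]
\label{prop:absolute}
If $K$ has a successor contraction, then $K$ is a limit diagram, and so
is its composite with any functor.
\end{proposition}

\begin{proof}
The d\'ecalage $K\circ\suc$ is split, and hence is a limit diagram
\cite[Lemma~6.1.3.16]{HTT}. A retract of a limit diagram is a limit
diagram. Finally, every functor preserves the retraction.
\end{proof}

\begin{corollary}[Split covers]
\label{cor:split}
If $p\colon Y\to S$ has a section, then $F(S)\to\Desc_F(p)$ is an
equivalence for every contravariant functor $F$ with values in $\Hcat$.
Its inverse is given by restriction along any section.
\end{corollary}

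\begin{proof}
A section $s$ defines morphisms $Y^{[q]}\to Y^{[q+1]}$ by placing $s$
in a new first coordinate. They induce a successor contraction on
$F(Y^{[\bullet]})$; see \cite[Section~6]{Nunes2026}. The composite
$F(S)\to\Desc_F(p)\to F(Y)\xrightarrow{s^*}F(S)$ is the identity, which
identifies the inverse.
\end{proof}

\section{Collapses and clutching}
\label{sec:collapse}

We now construct the covers. Throughout this section, $Q=\Spec R$ is an
affine $k$-scheme.

\subsection{Collapsing a deep ideal}

\begin{definition}[Deep ideal and collapse]
A proper ideal $J\subset R$ is \emph{deep} if it is generated by
nonzerodivisors $f_0,f_1,\ldots$ such that $f_m\in f_{m+1}^2R$ for all
$m$. Put $D=V(J)$. The \emph{collapse} of a flat affine $Q$-scheme
$U=\Spec R'$ is
\[
  U/D=\Spec(k\oplus JR'),
\]
where $k\oplus JR'$ is obtained by adjoining a unit to $JR'$. The ideal
$JR'$ defines its \emph{base point} $o$.
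\end{definition}

Fix a deep ideal $J$, and put $A=k\oplus J\subset R$ and
$S=Q/D=\Spec A$. The collapse is functorial in $U$. There is a natural
morphism $U\to U/D$, whose fibre over $o$ is $U\times_QD$. Moreover,
\begin{equation}
\label{eq:wedge}
  \emptyset/D=o,\qquad (U\sqcup U')/D=(U/D)\vee(U'/D),
\end{equation}
where $X\vee X'=\Spec(\OO(X)\times_k\OO(X'))$.

\begin{proposition}[Flatness of the collapse]
\label{prop:flat}
Let $U$ and $U'$ be flat affine $Q$-schemes.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item If $U\to Q$ is faithfully flat, then so is $U/D\to S$.
\item The morphism $(U\times_QU')/D\to(U/D)\times_S(U'/D)$ is an
isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
We first record three properties of $J$. By definition, $J^2=J$. Next,
\[
  f_mA\subset f_mR\subset f_{m+1}J\subset f_{m+1}A.
\]
Thus $J$ is the increasing union of the free $R$-modules $f_mR$, and
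also of the free $A$-modules $f_mA$. It is therefore flat over both $R$
and $A$. Finally, $J\otimes_AM=J\otimes_RM$ for every $R$-module $M$.
Indeed, for $j,j'\in J$ and $r\in R$ we have
$jj'r\otimes m=j\otimes j'rm=jj'\otimes rm$ in $J\otimes_AM$.

Write $U=\Spec R'$ and $U'=\Spec R''$, and put $A'=k\oplus JR'$ and
$A''=k\oplus JR''$.

In (i), the map $R\to R'$ is injective with $R$-flat cokernel. Hence
$A\to A'$ is injective with cokernel $J\otimes_R(R'/R)$. By Lazard's
theorem this cokernel is a filtered colimit of finite sums of copies of
$J$, so it is flat over $A$. An injective ring map with flat cokernel
is faithfully flat.

For (ii), tensor $0\to JR''\to A''\to k\to0$ over $A$ with $J$. Since
$J\otimes_Ak=J/J^2=0$, we obtain
\[
  J\otimes_AA''=J\otimes_RJR''=JR''.
\]
It follows that
$JR'\otimes_AA''=R'\otimes_RJ\otimes_AA''=J(R'\otimes_RR'')$ and that
$k\otimes_AA''=k$. Tensoring $0\to JR'\to A'\to k\to0$ with $A''$ now
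gives an exact sequence
\[
  J(R'\otimes_RR'')\longrightarrow A'\otimes_AA''
  \longrightarrow k\longrightarrow0.
\]
The canonical map $A'\otimes_AA''\to k\oplus J(R'\otimes_RR'')$ is the
identity on both outer terms. Hence it is bijective.
\end{proof}

\subsection{The wedge condition}

\begin{definition}[Wedge condition]
A contravariant functor $F$ from affine $S$-schemes to $\Hcat$
satisfies the \emph{wedge condition} if
\[
  F(X\vee X')\longrightarrow F(X)\times_{F(o)}F(X')
\]
is an equivalence whenever $X$ and $X'$ are collapses.
\end{definition}

\begin{lemma}[Torsors on a wedge]
\label{lem:wedge}
Let $G$ be a smooth commutative group algebraic space over $k$. Then
$R\Gamma_{\et}(-,G)$ and the groupoid of $G$-torsors satisfy the wedge
condition.
\end{lemma}

\begin{proof}
Let $i$, $i'$ and $i_o$ be the closed immersions of $X$, $X'$ and $o$
into $X\vee X'$. Consider the sequence of sheaves on its small \'etale
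site
\[
  0\longrightarrow G\longrightarrow i_*G\oplus i'_*G
  \longrightarrow i_{o*}G\longrightarrow0.
\]
It is exact away from $o$. The strict henselization at $o$ is
$O\times_kO'$, where $O$ and $O'$ are those of $X$ and $X'$. The map
$G(O)\to G(k)$ is split surjective. Moreover,
\[
  G(O\times_kO')=G(O)\times_{G(k)}G(O').
\]
To see this, fix a point of $G(k)$ and lift it to an affine \'etale
chart of $G$. Over the three henselian local rings, the points of $G$
reducing to the fixed point correspond bijectively to the points of the
chart reducing to the lift. The formula is clear for the chart.

The sequence is therefore exact. Closed immersions have no higher
direct images, so $R\Gamma_{\et}(-,G)$ satisfies the wedge condition.
The groupoid of torsors is $\Omega^\infty(R\Gamma_{\et}(-,G)[1])$, and
$\Omega^\infty$ preserves limits.
\end{proof}

\subsection{From descent data to clutching data}

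Let $U_1,\ldots,U_r$ be an affine open cover of $Q$. For
$I\subset\{1,\ldots,r\}$, put
\begin{equation}
\label{eq:cover}
  U_I=\bigcap_{i\in I}U_i,\qquad P_I=U_I/D,\qquad
  Y=\Bigl(\coprod_iU_i\Bigr)\Big/D=P_1\vee\cdots\vee P_r.
\end{equation}
Let $p\colon Y\to S$ be the projection, and let $p_I$ be its base
change to $P_I$. If $I\neq\emptyset$, then $P_I\to S$ factors through
$Y$, so $p_I$ has a section. By Corollary~\ref{cor:split}, the second
arrow in
\begin{equation}
\label{eq:zigzag}
  \Desc_F(p)\longrightarrow\lim_{I\neq\emptyset}\Desc_F(p_I)
  \longleftarrow\lim_{I\neq\emptyset}F(P_I)
\end{equation}
is an equivalence for every $F$. We obtain the \emph{clutching
morphism}
\[
  \cl_F\colon\Desc_F(p)\longrightarrow\lim_{I\neq\emptyset}F(P_I).
\]
It is natural in $F$ and compatible with the restriction maps from
$F(S)$.

\begin{theorem}[Clutching]
\label{thm:clutching}
The morphism $p$ is faithfully flat. If $F$ satisfies the wedge
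condition, then $\cl_F$ is an equivalence.
\end{theorem}

\begin{proof}
The first assertion is Proposition~\ref{prop:flat}(i). For the second,
interchange the two limits in the middle term of \eqref{eq:zigzag}. It
then suffices to prove that
\begin{equation}
\label{eq:cube}
  F(X)\longrightarrow\lim_{I\neq\emptyset}F(X\times_SP_I)
\end{equation}
is an equivalence for $X=Y^{[q]}$ and $q\geq1$.

If $X=U/D$, then $X\times_SP_I=(U\times_QU_I)/D$ by
Proposition~\ref{prop:flat}(ii). Suppose that $U\to Q$ factors through
some $U_i$. Then the cube $I\mapsto F(X\times_SP_I)$ is constant in the
direction $i$, so \eqref{eq:cube} is an equivalence. This includes the
case $U=\emptyset$.

By \eqref{eq:wedge} and the wedge condition, the cube of $U\sqcup U'$
is the fibre product of the cubes of $U$ and $U'$ over the cube of
$\emptyset$. Hence \eqref{eq:cube} is an equivalence for the collapse
of any finite disjoint union of such schemes $U$. By
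Proposition~\ref{prop:flat}(ii), $Y^{[q]}$ is the collapse of
$\coprod U_{i_1}\cap\cdots\cap U_{i_q}$, which is of this form.
\end{proof}

For $r=2$ and $F$ valued in groupoids, the last assertion of
Corollary~\ref{cor:split} makes $\cl_F$ explicit. It sends a descent
datum $(X,\theta)$ to the restrictions of $X$ to $P_1$ and $P_2$, glued
by the restriction of $\theta$ along
$P_{12}=P_1\times_SP_2\to Y\times_SY$.

\section{Algebraic spheres and non-effective descent}
\label{sec:spaces}

We apply the clutching theorem to the boundary of a cube. A tower of
ramified covers makes the ideal of the boundary deep, while every stage
of the tower remains smooth.

\subsection{The spheres}

The polynomial $\varphi(t)=3t^2-2t^3$ is nonconstant in every
characteristic. It fixes $0$ and $1$, and satisfies
\begin{equation}
\label{eq:phi}
  \varphi(t)\bigl(1-\varphi(t)\bigr)=t^2(1-t)^2(3-2t)(1+2t).
\end{equation}
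Let
\[
  L=\lim\bigl(\cdots\xrightarrow{\varphi}\Aff^1
  \xrightarrow{\varphi}\Aff^1\bigr),
\]
with coordinates $x_0,x_1,\ldots$ such that $x_m=\varphi(x_{m+1})$.
This is an integral affine scheme with two distinguished points $0$ and
$1$. We regard it as a scheme over $\Aff^1$ through $x_0$.

Let $f_m\in\OO(L^n)$ be the product of the functions $x_m(1-x_m)$ over
the $n$ factors. By \eqref{eq:phi}, these elements generate a deep
ideal. Write $\square^n=\Aff^n$, and let $\partial\square^n$ be the
union of the hyperplanes on which some coordinate is $0$ or $1$. The
deep ideal defines the closed subscheme
\[
  D_n=\lim\bigl(\cdots\xrightarrow{\varphi}\partial\square^n
  \xrightarrow{\varphi}\partial\square^n\bigr)\subset L^n.
\]

\begin{definition}[Algebraic sphere]
The \emph{$n$-sphere} is the collapse $S_n=L^n/D_n$.
\end{definition}

\subsection{The clutching function}

Let $H$ be a smooth commutative algebraic group, written additively,
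and let $u\in H(k)$ have infinite order. Suppose given an open subset
$V\subset\Aff^1$ containing $0$ and $1$, and a morphism
\[
  h\colon V\longrightarrow H,\qquad h(0)=0,\quad h(1)=u.
\]
For $H=\Ga$ in characteristic zero, take $u=1$ and $h(x)=x$. For
$H=\Gm$, take $h(x)=1+(u-1)x$ on the open subset where it is
invertible.

Translation by $u$ is a free action of $\Z$ on $H$. The quotient
$G=H/\Z$ is a smooth quasi-compact group algebraic space, and $H\to G$
is a $\Z$-torsor. Write $\bar h\colon V\to G$ for the class of $h$.

Let $N=\Spec\bigl(k\oplus x(1-x)\OO(V)\bigr)$ be the nodal curve
obtained from $V$ by identifying $0$ and $1$. It has a $\Z$-torsor
$\widetilde N$, formed from copies $V_j$ of $V$, for $j\in\Z$, by
gluing $1\in V_j$ to $0\in V_{j+1}$. The morphisms
$h+ju\colon V_j\to H$ glue to an equivariant morphism
$\widetilde N\to H$. Hence $\bar h$ factors through a morphism $N\to G$
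that sends the node to zero.

For the rest of this section, let $Q\subset L^2$ be the preimage of
$V\times\Aff^1$, and put $D=D_2\cap Q$ and $S=Q/D$. The ideal $J$ of
$D$ is again deep. Let $x,y$ be the coordinates of $V\times\Aff^1$, and
use the notation \eqref{eq:cover} for the cover
\[
  U_1=\{y\neq0\},\qquad U_2=\{y\neq1\}.
\]
On $U_{12}$, the function $x(1-x)=f_0/(y(1-y))$ belongs to
$J\OO(U_{12})$. The projection $U_{12}\to V$ therefore induces a
morphism $P_{12}\to N$. We define the \emph{clutching function} to be
the composite
\[
  \gamma\colon P_{12}\longrightarrow N\longrightarrow G.
\]
It satisfies $\gamma(o)=0$, and its pullback to $U_{12}$ is
$\bar h(x)$.

Glue the trivial torsors on $P_1$ and $P_2$ by $\gamma$. By
Lemma~\ref{lem:wedge} and Theorem~\ref{thm:clutching}, this clutching
datum comes from a descent datum $(X,\theta)$ on a $G$-torsor $X$ over
$Y$. The torsor $X$ is trivial. Indeed, it is obtained by gluing two
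trivial torsors at $o$ along an element of $G(k)$, and this element can
be absorbed into either trivialization.

\subsection{Non-effectiveness}

\begin{theorem}[Non-effective fpqc descent]
\label{thm:spaces}
There is no algebraic space $Z$ over $S$ such that $Z\times_SY$, with
its canonical descent datum, is isomorphic to $(X,\theta)$.
\end{theorem}

\begin{proof}
Suppose that $Z$ exists. Smoothness and surjectivity of a morphism of
algebraic spaces are fpqc local on the base, so $Z\to S$ is smooth and
surjective. It therefore has a section over an affine \'etale
neighbourhood $S'\to S$ of $o$. After shrinking $S'$, we may assume
that its fibre over $o$ is a single $k$-point $o'$.

By the description of $\cl_F$ following Theorem~\ref{thm:clutching},
there are identifications $Z\times_SP_i=G\times P_i$ that differ by
$\gamma$ over $P_{12}$. The section thus gives elements
\[
  b_i\in G(P_i\times_SS'),\qquad
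  b_1=\gamma+b_2\quad\text{on }P_{12}\times_SS'.
\]
Since $\gamma(o)=0$, they have the same value at $o'$. Subtracting this
constant from both, we may assume that $b_1(o')=b_2(o')=0$.

Put $W=Q\times_SS'$ and $W_i=U_i\times_SS'$. The pullback of $b_1$ to
$W_1$ and the element $\bar h(x)+b_2$ of $G(W_2)$ agree on
$W_1\cap W_2$. They glue to a morphism $g\colon W\to G$.

The scheme $W$ is affine and \'etale over $Q$, so it is a cofiltered
limit of smooth affine $k$-schemes. The group $H^1_{\et}(-,\Z)$
vanishes on normal noetherian schemes, and hence on $W$. Therefore $g$
lifts to a morphism
\[
  \tilde g\colon W\longrightarrow H.
\]

Since $D\to S$ factors through $o$, we have $W\times_QD=D$, and this
closed subscheme of $W$ maps to $o'$. Both $b_1$ and $b_2$ vanish on
it, where defined. Thus $g=0$ on $D\cap U_1$ and $g=\bar h(x)$ on
$D\cap U_2$.

Let $\widetilde V\subset L$ be the preimage of $V$. The scheme $D$
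contains the four integral schemes
\[
  \{0\}\times L,\qquad \widetilde V\times\{1\},\qquad
  \{1\}\times L,\qquad \widetilde V\times\{0\}.
\]
Since $\bar h(0)=\bar h(1)=0$, the morphism $g$ vanishes on the first
three. On each of them $\tilde g$ factors through $\Z$, and is
therefore constant. Following these three sides gives
\[
  \tilde g(0,0)=\tilde g(0,1)=\tilde g(1,1)=\tilde g(1,0).
\]
On the fourth side, $g=\bar h(x)$, so $\tilde g-h(x)$ is constant. This
gives $\tilde g(1,0)-\tilde g(0,0)=u\neq0$, a contradiction.
\end{proof}

\begin{corollary}[An algebraic stack that is not an fpqc stack]
The stack $BG$ is algebraic and smooth over $k$, and it does not
satisfy descent along $Y\to S$.
\end{corollary}

\begin{proof}
It is algebraic and smooth because $G$ is a smooth group algebraic
space. The pair $(X,\theta)$ is a descent datum for an object of $BG$.
An object of $BG(S)$ is an algebraic space over $S$, so
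Theorem~\ref{thm:spaces} shows that this datum is not effective.
\end{proof}

This completes the proof of Theorem~B.

\section{Fundamental classes and fpqc cohomology}
\label{sec:cohomology}

The clutching theorem also produces cohomology classes on every sphere.
To show that they remain nonzero on a strict henselization, we map fpqc
cohomology to a theory that has weights and commutes with filtered
colimits of rings.

\subsection{The \texorpdfstring{$\ell$}{l}-adic realization}

Fix a prime $\ell$ invertible in $k$. For $X$ of finite type over $k$,
put $R\Gamma(X,\Ql)=(\lim_mR\Gamma_{\et}(X,\Z/\ell^m))[1/\ell]$. For an
arbitrary $k$-algebra $C$, put
\[
  \E(\Spec C)=\operatorname*{colim}_{C_0\to C}R\Gamma(\Spec C_0,\Ql),
\]
where $C_0$ runs through the $k$-algebras of finite type mapping to
$C$. The functor $\E$ is coconnective, has cup products, and commutes
with filtered colimits of rings. We write $\E^j$ for its cohomology
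groups.

\begin{lemma}[Descent for the realization]
\label{lem:realization}
The functor $\E$ is an fpqc sheaf on affine $k$-schemes.
\end{lemma}

\begin{proof}
It carries finite disjoint unions to products. \'Etale cohomology with
torsion coefficients satisfies descent along universally subtrusive
morphisms of affine schemes \cite[Theorem~5.4]{BhattMathew2021}. Hence
$\E$ satisfies descent along such morphisms between affine schemes of
finite type.

Let $C\to B$ be faithfully flat, and write $B$ as a filtered colimit of
finitely presented $C$-algebras $B_i$. Each $\Spec B_i\to\Spec C$ is
universally subtrusive, because it is refined by $\Spec B$. A finitely
presented universally subtrusive morphism descends to a universally
subtrusive morphism over a finitely generated subalgebra of $C$
\cite[Theorem~6.4]{Rydh2010}. Thus each $C\to B_i$ is a filtered
colimit of maps along which $\E$ satisfies descent. Since $\E$ is
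coconnective, descent passes to $C\to B_i$ and then to $C\to B$.
\end{proof}

The unit of $\E$ therefore induces a morphism
$\rho\colon R\Gamma_{\fpqc}(-,\Z)\to\E$.

We use Deligne's theory of weights in the following form
\cite[Section~3.3]{WeilII}, \cite[Section~6]{Jannsen1990}. Any finite
diagram of separated $k$-schemes of finite type is defined over a
finitely generated subfield. The $\ell$-adic cohomology groups are then
mixed Galois representations. Pullbacks, connecting maps and K\"unneth
isomorphisms are equivariant. If $X$ is smooth, all weights of
$H^j(X,\Ql)$ are at least $j$.

\subsection{The fundamental class}

Let $n\geq2$. The cohomology of the pair $(\Aff^1,\{0,1\})$ is
concentrated in degree one, where it is the cokernel of
$H^0(\Aff^1)\to H^0(\{0,1\})$. This cokernel has weight zero, and
$\varphi^*$ acts on it as the identity. By the K\"unneth formula,
$H^*(\square^n,\partial\square^n;\Ql)$ is a line in degree $n$, with
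the same two properties.

Cover $\Aff^1$ by $\{x\neq0\}$ and $\{x\neq1\}$. The function $1$ on
their intersection is a \v Cech cocycle with values in the locally
constant integer functions that vanish on $\{0,1\}$. It represents a
generator of $H^1(\Aff^1,\{0,1\};\Z)$. Its $n$-fold external product is
an integral \v Cech class $z$ for the product cover of $\square^n$, and
the image of $z$ spans $H^n(\square^n,\partial\square^n;\Ql)$. Write
this image as $\partial\omega$. Then
\begin{equation}
\label{eq:boundary}
  H^*(\partial\square^n,\Ql)=\Ql\cdot1\oplus\Ql\cdot\omega,
\end{equation}
where $\omega$ has degree $n-1$ and weight zero, and
$\varphi^*\omega=\omega$.

Pull the product cover back to $L^n$, and use the notation
\eqref{eq:cover} for it. For a functor $F$ on affine $S_n$-schemes with
values in complexes, put
\[
  F^{\rel}(X)=\operatorname{fib}
  \bigl(F(X)\to F(X\times_{S_n}o)\bigr).
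\]
If $F$ is an fpqc sheaf, then so is $F^{\rel}$.

Let $M(X)$ be the group of locally constant integer functions on $X$
that vanish over $o$, regarded as a complex in degree zero. For
$U=\Spec R'$ flat over $L^n$, we have $M(U/D_n)=M(U)$. Indeed, both
groups consist of the integer combinations of orthogonal idempotents
of $JR'$. In particular, $M$ satisfies the wedge condition.
Theorem~\ref{thm:clutching} now gives
\[
  H^n\Bigl(\lim_{I\neq\emptyset}M(U_I)\Bigr)
  =H^n\Bigl(\lim_{I\neq\emptyset}M(P_I)\Bigr)
  \cong H^n\bigl(\Desc_M(p)\bigr)
  \longrightarrow H^n_{\fpqc}(S_n,o;\Z).
\]
The first group is \v Cech cohomology for the cover of $L^n$.

\begin{definition}[Fundamental class]
The \emph{fundamental class} $\sigma_n\in H^n_{\fpqc}(S_n,o;\Z)$ is the
image of the pullback of $z$ under this composite.
\end{definition}

By construction, $\sigma_n$ is represented by a \v Cech cocycle for
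$p\colon Y\to S_n$. Apply the naturality of $\cl$ to $M\to\E^{\rel}$,
and then restrict from $P_I$ to $U_I$. Since $\E^{\rel}$ is a Zariski
sheaf, this gives
\begin{equation}
\label{eq:pullback}
  \rho(\sigma_n)|_{L^n}=\partial\omega
  \quad\text{in }\E^n(L^n,D_n).
\end{equation}

\begin{proposition}[Survival under strict henselization]
\label{prop:survival}
Let $T$ be a smooth affine $k$-scheme, let $t\in T(k)$, and let
$\alpha\in H^e(T,\Ql)$. Suppose that $\alpha$ is pulled back from a
variety whose $H^e$ is pure of weight $w<n-1+e$, and that $\alpha$ is
nonzero on every nonempty \'etale $T$-scheme of finite type. Let $O$ be
the strict henselization of $S_n\times T$ at $(o,t)$. Then
$\rho(\sigma_n)\times\alpha$ is nonzero in $\E^{n+e}(\Spec O)$.
\end{proposition}

\begin{proof}
Put $j=n-1+e$, and suppose that the class vanishes. Since $\E$ commutes
with filtered colimits, it vanishes on an affine \'etale neighbourhood
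$S'\to S_n\times T$ of $(o,t)$. Put
\[
  T'=S'\times_{S_n}o,\qquad W=S'\times_{S_n}L^n.
\]
Then $T'$ is a nonempty affine \'etale $T$-scheme, and the preimage of
$D_n$ in $W$ is $D_n\times T'$.

The relative class $\rho(\sigma_n)\times\alpha\in\E^{j+1}(S',T')$ has
the form $\partial\beta$ for some $\beta\in H^j(T',\Ql)$. Pull this
equation back to $(W,D_n\times T')$. By \eqref{eq:pullback}, the class
\[
  \zeta=\omega\times\alpha-1\times\beta\in\E^j(D_n\times T')
\]
has zero boundary. It is therefore the restriction of a class in
$\E^j(W)$.

The scheme $W$ is affine and \'etale over $L^n\times T$, so it is a
cofiltered limit of smooth affine $k$-schemes. The class just obtained
comes from one of them, say $W_0$. The morphism $D_n\times T'\to W_0$
factors through a finite stage $\partial\square^n\times T'$ of the
tower. By \eqref{eq:boundary}, the transition maps of this tower induce
the identity on cohomology. Hence $\zeta$ lies in the image of
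\[
  H^j(W_0,\Ql)\longrightarrow H^j(\partial\square^n\times T',\Ql).
\]
Project to the K\"unneth summand $\omega\otimes H^e(T',\Ql)$. The image
of $H^j(W_0,\Ql)$ in this summand has weights at least $j$, and it
contains $\omega\otimes\alpha$. But $\omega\otimes\alpha$ is a nonzero
element of a subrepresentation that is pure of weight $w<j$. This is a
contradiction.
\end{proof}

\subsection{The comparison theorem}

\begin{theorem}[Fpqc cohomology of strictly henselian rings]
\label{thm:classes}
Let $G$ be $\Z$ or a smooth commutative algebraic group over $k$.
Suppose that one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item $G=\Z$ and $n\geq2$;
\item $G^0$ is not affine and $n\geq2$;
\item $G^0$ is affine but not unipotent, and $n\geq3$.
\end{enumerate}
Then there is a strictly henselian local $k$-algebra $O$ such that
$H^n_{\fpqc}(\Spec O,G)$ contains an element of infinite order.
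\end{theorem}

\begin{proof}
In case (i), apply Proposition~\ref{prop:survival} with $T=\Spec k$,
$\alpha=1$ and $e=w=0$. The class $\sigma_n$ has infinite order over
$O$, because its image in a $\Ql$-vector space is nonzero.

In the other cases, $G^0$ has a quotient $G'$ which is a nonzero
abelian variety in case (ii) and is $\Gm$ in case (iii). Precomposing
with multiplication by the order of $G/G^0$ gives a homomorphism
$\psi\colon G\to G'$ that is surjective on $G^0$.

Choose a nonzero linear form $\lambda\colon T_\ell G'\to\Z_\ell$ on the
Tate module. The Kummer sequences of $G'$, followed by $\lambda$,
define a natural map $G'(X)\to R\Gamma(X,\Ql)[1]$ for $X$ affine of
finite type. Passing to filtered colimits gives a morphism of fpqc
sheaves
\[
  \kappa\colon G'\longrightarrow\E[1].
\]

Let $T\subset G^0$ be a nonempty affine open subset, let $g\in G(T)$ be
the inclusion, and put $\alpha=\kappa(\psi g)\in H^1(T,\Ql)$. This is
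the pullback of the nonzero class
$\pi_1(G')\to T_\ell G'\xrightarrow{\lambda}\Z_\ell$ in $H^1(G',\Ql)$.
The latter group is pure of weight $1$ in case (ii) and of weight $2$
in case (iii). A dominant morphism of normal varieties has open image
on fundamental groups, so $\alpha$ is nonzero on every nonempty \'etale
$T$-scheme of finite type. Thus Proposition~\ref{prop:survival} applies
with $e=1$.

Over $T$, the element $g$ is a morphism of sheaves $\Z\to G$. Put
\begin{equation}
\label{eq:xi}
  \xi=g_*\sigma_n\in H^n_{\fpqc}(S_n\times T,G).
\end{equation}
The composite $\kappa\psi g\colon\Z\to\E[1]$ is the unit followed by
cup product with $\alpha$. Hence $\kappa\psi$ sends $\xi$ to
$\pm\rho(\sigma_n)\times\alpha$. It follows that $\xi$ has infinite
order over $O$.
\end{proof}

\begin{corollary}[Comparison]
\label{cor:comparison}
For a smooth commutative algebraic group $G$ over $k$, the following
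conditions are equivalent:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item $H^n_{\et}(X,G)\to H^n_{\fpqc}(X,G)$ is bijective for all $n$ and
all $k$-schemes $X$;
\item $G^0$ is unipotent.
\end{enumerate}
\end{corollary}

\begin{proof}
A strictly henselian local ring has no higher \'etale cohomology, so
(i) implies (ii) by Theorem~\ref{thm:classes}. Under (ii), $G$ is an
iterated extension of copies of $\Ga$ and a finite constant group, and
these extensions are exact in the \'etale topology. \'Etale cohomology
satisfies fpqc descent for $\Ga$ by descent of modules, and for finite
constant groups by \cite[Theorem~5.4]{BhattMathew2021}. The five lemma
gives (i).
\end{proof}

Theorem~\ref{thm:classes} and Corollary~\ref{cor:comparison} together
prove Theorem~C.

\subsection{Gerbes and higher stacks}

\begin{corollary}[Non-effective descent for proper stacks]
\label{cor:gerbes}
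Let $G$ be a nonzero abelian variety over $k$. There are a faithfully
flat morphism $Y'\to S'$ of affine $k$-schemes and a descent datum on
the smooth proper $Y'$-stack $BG\times Y'$ that is not effective in
algebraic stacks.
\end{corollary}

\begin{proof}
Take $n=2$, $S'=S_2\times T$ and $Y'=Y\times T$. The class
\eqref{eq:xi} is represented by a \v Cech cocycle $c\in G(Y'^{[3]})$.
Use the identity of $BG$ as the gluing equivalence over $Y'^{[2]}$, and
use $c$ as the automorphism of the identity functor over $Y'^{[3]}$.
The cocycle equation is the coherence condition over $Y'^{[4]}$.

If this datum were effective, the resulting algebraic stack would be
smooth and surjective over $S'$. It would then have an object over the
ring $O$ of Theorem~\ref{thm:classes}. Such an object gives a
$G$-torsor on $Y'_O$ and an isomorphism between its two pullbacks whose
coboundary is $\pm c$. This trivializes $\xi$ in
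$H^2_{\fpqc}(\Spec O,G)$, a contradiction.
\end{proof}

\begin{corollary}[Higher Artin stacks]
The \'etale Eilenberg--MacLane stacks $K(\Gm,3)$ and $K(G,2)$, for $G$
a nonzero abelian variety, are not fpqc sheaves.
\end{corollary}

\begin{proof}
If such a stack were an fpqc sheaf, it would compute both \'etale and
fpqc cohomology in the corresponding degree. This contradicts
Theorem~\ref{thm:classes}.
\end{proof}

\begin{remark}[Ferrand pushouts]
Our non-effective objects may be viewed as pinchings of algebraic
objects along $D\to o$. Alper, Hall, Halpern-Leistner and Rydh
construct such pushouts from an extension theorem for smooth charts
\cite[Theorem~1.2]{AHHLR2024}. That theorem assumes
quasi-separatedness and affine stabilizers, and its application to
pushouts must be read with both hypotheses. The space in
Theorem~\ref{thm:spaces} violates the first, and the stack in
Corollary~\ref{cor:gerbes} violates the second. The obstruction in the
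second case is the one found by Raynaud
\cite[Chapitre~XIII]{Raynaud1970}: a torsor under an abelian variety
can have infinite order on a cycle of curves, but has finite order on
a regular scheme.
\end{remark}

\section{The fpqc Brauer group}
\label{sec:brauer}

The weight inequality of Proposition~\ref{prop:survival} fails for
$\Gm$ in degree two. We now show that no cover produces a new class in
that degree. Rings in this section are arbitrary. We reduce to
valuation rings, a familiar device for functors that commute with
filtered colimits; compare \cite{BhattMathew2021}.

\subsection{Comparing two elements}

For $a,b\in R$, let $Z\subset\PP^1_R$ be defined by $ax_1=bx_0$. Its
two standard charts are the spectra of $R[t]/(at-b)$ and
$R[t]/(bt-a)$. Its fibres are projective lines over $V(a,b)$ and points
elsewhere. Part (iii) below follows the method of Artin for relative
curves \cite[Section~3]{BrauerIII}.

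\begin{lemma}[Cohomology of $Z$]
\label{lem:Z}
The following assertions hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item If $R$ is reduced, then $\Gamma(Z_C,\OO)=C$ for every flat
$R$-algebra $C$.
\item A line bundle on $Z$ that is trivial on all fibres is trivial
Zariski locally on $\Spec R$.
\item If $R$ is strictly henselian local, then $H^2_{\et}(Z,\Gm)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal of $Z$ is a quotient of $\OO(-1)$, so its $H^1$ vanishes.
Hence $R\to\Gamma(Z,\OO)$ is surjective. It is injective when $R$ is
reduced, because $Z\to\Spec R$ is surjective. Flat base change gives
(i).

For (ii) and (iii), we may assume that $R$ is local, with maximal ideal
$\mathfrak m$ and residue field $K$. We may also assume that
$a,b\in\mathfrak m$, since otherwise $Z=\Spec R$. The closed fibre is
then $\PP^1_K$.

In (ii), a limit argument makes $R$ noetherian. If $\mathcal L$ is
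trivial on $\PP^1_K$, then
$\mathfrak m^i\mathcal L/\mathfrak m^{i+1}\mathcal L$ is globally
generated on $\PP^1_K$, so its $H^1$ vanishes. A trivializing section
therefore lifts to all infinitesimal neighbourhoods, and hence to $Z$
by the theorem on formal functions. By properness, the lift vanishes
nowhere.

In (iii), a limit argument makes $R$ the strict henselization of a ring
of finite type over $\Z$. By Popescu's theorem
\cite[Tag~07GC]{Stacks}, its completion $\widehat R$ is a filtered
colimit of smooth $R$-algebras. Each of these has a retraction to $R$,
because $R$ is henselian. Thus
$H^2_{\et}(Z,\Gm)\to H^2_{\et}(Z_{\widehat R},\Gm)$ is injective, and
we may assume that $R$ is complete.

Let $\mathcal G$ be a $\Gm$-gerbe on $Z$. It is trivial on the closed
fibre, since $\operatorname{Br}(\PP^1_K)=\operatorname{Br}(K)=0$. A
trivialization lifts to all infinitesimal neighbourhoods, since
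coherent sheaves on $\PP^1_K$ have no $H^2$. We obtain compatible line
bundles of weight one on the reductions $\mathcal G_i$ of $\mathcal G$.

For a $\Gm$-gerbe on a proper scheme over a complete noetherian local
ring, the functor
$\operatorname{Coh}(\mathcal G)\to\lim_i\operatorname{Coh}(\mathcal G_i)$
is an equivalence \cite{KreschMathur2023}. This also follows from the
descent of formal properness along proper surjections
\cite[Section~1.1]{HLP2023}, because $\mathcal G$ becomes trivial on
the projectivization of a coherent sheaf of weight one with full
support. Our line bundles thus come from a coherent sheaf on
$\mathcal G$. This sheaf is invertible of weight one near the closed
fibre, and hence everywhere. It trivializes $\mathcal G$.
\end{proof}

\subsection{Reduction to valuation rings}

Fix a ring $A$ and a class $\xi\in H^2_{\fpqc}(\Spec A,\Gm)$. Choose a
faithfully flat $A$-algebra $B$ on which $\xi$ vanishes. Let
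$\mathcal P=\tau_{\leq1}R\Gamma(-,\Gm)$. Its cohomology groups are the
units and the Picard group, so it is the same in the \'etale, fppf and
fpqc topologies. For an $A$-scheme $X$, put
\[
  \Phi(X)=H^2\bigl(\Desc_{\mathcal P}(X_B\to X)\bigr).
\]
Descent for $R\Gamma_{\fpqc}(-,\Gm)$ and the truncation triangle give
\begin{equation}
\label{eq:Phi}
  \Phi(X)=\ker\bigl(H^2_{\fpqc}(X,\Gm)\to H^2_{\fpqc}(X_B,\Gm)\bigr).
\end{equation}
In particular, $\xi\in\Phi(A)$. Units and Picard groups commute with
filtered colimits of rings, and hence so does $\Phi$.

Call an $A$-algebra $R$ \emph{good} if $\xi$ vanishes on an \'etale
cover of $\Spec R$. Equivalently, $\xi$ vanishes on every strict
henselization of $R$. Every algebra over a good algebra is good.

\begin{lemma}[Good algebras]
\label{lem:good}
Let $R$ be an $A$-algebra.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item If $R$ is good and is a filtered colimit of $A$-algebras $R_i$,
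then some $R_i$ is good.
\item If $R_{\mathrm{red}}$ is good, then $R$ is good.
\item If $R$ is a valuation ring, then $R$ is good.
\item If $R[t]/(at-b)$ and $R[t]/(bt-a)$ are good for some $a,b\in R$,
then $R$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
An affine \'etale cover of $R$ is defined over some $R_i$, and $\Phi$
commutes with filtered colimits. This proves (i).

For (ii), part (i) gives a finitely generated nilpotent ideal $I$ such
that $R/I$ is good. By induction we may assume that $I^2=0$, and we may
take $R$ strictly henselian. For a flat $R$-algebra $C$, the fibre of
$\mathcal P(C)\to\mathcal P(C/IC)$ is $I\otimes_RC$ in degree zero. The
Amitsur complex of $I$ is exact in positive degrees. Hence
$\Phi(R)\to\Phi(R/I)$ is injective, and $\xi$ vanishes on $R$.

For (iii), write $R\otimes_AB$ as the union of its finitely generated
$R$-subalgebras $B_i$. Each $B_i$ is torsion-free, and hence flat. It
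is faithfully flat because $R\otimes_AB$ is, and it is finitely
presented by \cite[Premi\`ere partie, Corollaire~3.4.7]{RG1971}. The
class $\xi$ comes from $H^2(\Desc_{\mathcal P}(\Spec B_i\to\Spec R))$
for some $i$. It therefore comes from $H^2_{\mathrm{fppf}}(R,\Gm)$,
which equals $H^2_{\et}(R,\Gm)$
\cite[Th\'eor\`eme~11.7]{BrauerIII}.

For (iv), we may assume by (ii) that $R$ is reduced, and then that it
is strictly henselian. If $a$ or $b$ is a unit, one of the two given
algebras is $R$. Assume that neither is a unit. The class $\xi$ is
\'etale locally trivial on $Z$. Since fpqc $\Gm$-torsors are Zariski
locally trivial, the Leray spectral sequence shows that $\xi|_Z$ comes
from $H^2_{\et}(Z,\Gm)$. Thus $\xi|_Z=0$ by Lemma~\ref{lem:Z}(iii). By
\eqref{eq:Phi}, it remains to prove that $\Phi(R)\to\Phi(Z)$ is
injective.

Let $C$ be a flat $R$-algebra. By Lemma~\ref{lem:Z}(i) and (ii), the
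map $\mathcal P(C)\to\mathcal P(Z_C)$ is bijective on units, and the
sequence
\[
  0\longrightarrow\Pic(C)\longrightarrow\Pic(Z_C)
  \xrightarrow{\ \deg\ }\Gamma\bigl(\Spec C/(a,b),\Z\bigr)
\]
is exact. Let $\Lambda(C)$ be the image of $\deg$. The cofibre of
$\mathcal P(C)\to\mathcal P(Z_C)$ is then $\Lambda(C)[-1]$. Taking
limits over the \v Cech nerve $C^\bullet$ of $R\to R\otimes_AB$ gives
an exact sequence
\[
  \Pic(Z)\longrightarrow H^0\bigl(\Lambda(C^\bullet)\bigr)
  \longrightarrow\Phi(R)\longrightarrow\Phi(Z).
\]
The second group embeds in $\Gamma(\Spec R/(a,b),\Z)=\Z$, and $\OO(1)$
maps to $1$. The first arrow is therefore surjective, and the last is
injective.
\end{proof}

\begin{theorem}[The fpqc Brauer group]
\label{thm:brauer}
The map $H^n_{\et}(X,\Gm)\to H^n_{\fpqc}(X,\Gm)$ is bijective for every
scheme $X$ if and only if $n\leq2$.
\end{theorem}

\begin{proof}
For $n\geq3$, apply Theorem~\ref{thm:classes}(iii). For $n\leq2$, the
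Leray spectral sequence reduces the assertion to showing that fpqc
classes of degrees one and two are \'etale locally trivial. This is
classical in degree one. In degree two, we must show that $A$ is good
for every $A$ and $\xi$ as above.

Suppose that $A$ is not good, and well-order the pairs $(a,b)$ of its
elements. By Lemma~\ref{lem:good}(iv), we can adjoin a solution of one
of the equations $at=b$ and $bt=a$ so that the resulting algebra is not
good. Treat all pairs in turn, taking colimits at limit stages. By
Lemma~\ref{lem:good}(i), none of these colimits is good. Repeat this
construction countably many times and take the colimit once more.

We obtain an algebra $R$ that is not good, in which one of any two
elements divides the other. The zero ring is good, so $R\neq0$. If
$ab=0$ in $R_{\mathrm{red}}$ and $a$ divides $b$, then $b^2=0$, and so
$b=0$. Hence $R_{\mathrm{red}}$ is a domain, and therefore a valuation
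ring. By Lemma~\ref{lem:good}(ii) and (iii), $R$ is good, a
contradiction.
\end{proof}

\end{document}
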